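# Optimal estimation of $L_r$ norms and policy values under Hölder smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless $r$ is an even integer, the minimax rate for estimating the $L_r$ norm of a Hölder-smooth signal in white noise has been known only up to a power of $\log n$. We show that it is $n^{-s/(2s+d)}(\log n)^{-(s+d)/(2s+d)}$, for every smoothness $s$, dimension $d$ and non-even $r\ge 1$. This is strictly faster than the best previous upper bound, which is sharp on the larger Besov balls. The case $r=1$ covers the value of the optimal treatment rule. For that case we also give a lower confidence bound which is valid without any smoothness, and which attains the minimax rate adaptively for $s\le 1$.

## 1. Introduction

Many quantities that summarize an unknown function depend on it non-smoothly. If $\tau$ is a conditional average treatment effect, the gain from treating exactly those who benefit is $\int\max(\tau,0)$. Up to a linear term, this is half the $L_1$ norm of $\tau$. The difficulty in estimating it comes from the regions where the sign of $\tau$ cannot be learnt from the data.

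The benchmark for such problems is due to Lepski, Nemirovski and Spokoiny (1999), who studied the $L_r$ norm of an $s$-Hölder signal in one-dimensional white noise. For even $r$ they found the exact rate. For $r=1$ they gave an estimator with error $O\{(n\log n)^{-s/(2s+1)}\}$, and for non-even $r$ a lower bound that is smaller by a power of $\log n$. Cai and Low (2011) solved the corresponding problem for a vector of normal means. Han, Jiao and Mukherjee (2020) then showed that $(n\log n)^{-s/(2s+1)}$ is the exact rate, for all non-even $r$, on Besov balls $B^s_{p,\infty}$ with $r\le p<\infty$. Their upper bound applies to Hölder balls, but their least favourable signals are not uniformly Hölder. To our knowledge, the original problem has remained open. Work on optimal policy values has mostly sought root-$n$ inference under additional conditions on $\tau$ near zero (Luedtke and van der Laan, 2016; Whitehouse, Austern and Syrgkanis, 2025).

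Our lower confidence bound draws on an idea that Dukes, Stensrud, Brioschi and Hudson (2024) used to test effect homogeneity. They write the non-smooth target as a supremum, over treatment rules, of functionals that are linear in $\tau$. Any class of rules, deterministic or stochastic, gives a lower bound on the target, whether or not it contains the optimal rule. The class can therefore be chosen to make inference tractable. They do not study minimax estimation.

In this paper, we show that the minimax rate on Hölder balls is
$$
\rho_n=n^{-s/(2s+d)}(\log n)^{-(s+d)/(2s+d)}. \tag{1}
$$
For a Lipschitz signal on an interval, this is $n^{-1/3}(\log n)^{-2/3}$ rather than $(n\log n)^{-1/3}$. Passing to a stochastic rule turns the target into the integral of an entire function of $\tau(x)$. Restricting to piecewise constant rules, following the idea of Dukes et al., gives bounds that hold for every signal, so that maximizing over them yields adaptation. The main new step is an extrapolation across resolution levels, which recovers the contribution of details lying below the noise level.

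Several other tools are borrowed. Estimating a smooth surrogate without bias, and proving lower bounds by matching moments, go back to Lepski et al. (1999) and Cai and Low (2011). Matching moments while keeping the $r$th moment small is an idea of Han et al. (2020). Removing bias with imaginary noise appears in Stefanski (1989). Extrapolation in an artificial parameter is familiar from Cook and Stefanski (1994).

## 2. Preliminaries

### 2.1 Notation and review

We observe
$$
dY(x)=\tau(x)\,dx+n^{-1/2}\,dW(x),\qquad x\in[0,1]^d,
$$
where $W$ is white noise and $\tau\in L_2$. This is the usual idealization of a randomized trial with uniform covariates. Procedures may use auxiliary randomization. For $s>0$, let $\ell=\lceil s\rceil-1$.

**Assumption 1.** (Hölder smoothness) The partial derivatives of $\tau$ of orders $0,\dots,\ell$ are bounded by $L$. Those of order $\ell$ satisfy $|\partial^\alpha\tau(x)-\partial^\alpha\tau(x')|\le L|x-x'|^{s-\ell}$.

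We write $\Sigma(s,L)$ for this class. Let $\Pi_j$ be the orthogonal projection onto functions that are polynomials of degree at most $\ell$ on each dyadic cube of side $2^{-j}$. These spaces are nested. There is a constant $C_0=C_0(s,d)$ such that the kernel of $\Pi_j$ and every $\tau\in\Sigma(s,L)$ satisfy
$$
\Pi_j(x,x)\le C_02^{jd},\qquad \|\tau-\Pi_j\tau\|_\infty\le C_0L2^{-js}. \tag{2}
$$
The first bound follows by scaling. The second holds because $\Pi_j$ reproduces Taylor polynomials and is bounded on $L_\infty$ uniformly in $j$. If $s\le1$, then $\Pi_j$ averages over cubes and we take $C_0=\sqrt d$.

### 2.2 Estimands

Our main estimand is $\|\tau\|_r$, for fixed $r\ge1$. When $r=1$ it has a policy interpretation. Call $g:[0,1]^d\to[-1,1]$ a *rule*; it assigns treatment with probability $\{1+g(x)\}/2$. Then
$$
\|\tau\|_1=\sup_g\int\tau g,\qquad \theta^+:=\int\max(\tau,0)=\frac12\Big(\|\tau\|_1+\int\tau\Big). \tag{3}
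$$

## 3. Methodology

### 3.1 Strategy for inference

The supremum in (3) is attained by the discontinuous rule $\operatorname{sgn}\tau$. We randomize its threshold. Fix an integer $p$ with $2p>r+1$, and let $\xi$ have density
$$
\phi(t)\propto\left\{\frac{\sin(t/2p)}{t/2p}\right\}^{2p}.
$$
Define
$$
G(w)=\int_{\mathbb R}|t|^r\phi(w-t)\,dt,
$$
so that $G(u)=E|u+\xi|^r$ for real $u$. For $r=1$ and $\Omega>0$, the quantity $\Omega^{-1}\int G(\Omega\tau)$ is the expected supremum in (3) after $\tau$ is shifted by $\xi/\Omega$. On average, the maximizer is the stochastic rule $G'(\Omega\tau)$.

**Lemma 1.** (The smoothed value) The function $G$ is entire. For real $u$ and complex $w$,
$$
|G(u+w)-G(u)|\le C(1+|u|)^{r-1}e^{2|w|},\qquad \big|G(u)-|u|^r\big|\le C(1+|u|)^{r-1},
$$
where $C$ depends only on $r$ and $p$. If $r=1$, then $G$ is 1-Lipschitz on $\mathbb R$ and $|u|\le G(u)\le|u|+E|\xi|$.

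All proofs are in Appendix A. Smoothing thus costs an error of order $1/\Omega$, and we want $\Omega$ to be as large as possible.

### 3.2 Estimation at a given resolution

Fix $s_0\in(0,s]$ and a small $\kappa>0$. For a base level $J$, set
$$
b=2^{s_0/2},\quad K=\kappa\log n,\quad R=\left\lceil\frac{6K}{(\sqrt b-1)\log b}\right\rceil,\quad \Omega=\Omega_J=\left(\frac{Kn}{C_02^{Jd}}\right)^{1/2}. \tag{4}
$$
Let $\Delta_0=\Pi_J$ and $\Delta_j=\Pi_{J+j}-\Pi_{J+j-1}$ for $1\le j\le R$. Generate an independent white noise $W'$, and put
$$
Z_j(x)=\Omega\int\Delta_j(x,x')\,\{dY(x')+in^{-1/2}dW'(x')\}=a_j(x)+\zeta_j(x),
$$
where $a_j=\Omega\Delta_j\tau$. We write $Z=(Z_0,\dots,Z_R)$, $a=(a_0,\dots,a_R)$ and $\bar a=\sum_ja_j=\Omega\Pi_{J+R}\tau$.

The ranges of the $\Delta_j$ are orthogonal, so $\zeta_0(x),\dots,\zeta_R(x)$ are independent. Each has independent centred Gaussian real and imaginary parts, whose common variance satisfies
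$$
v_j(x)\le K2^{jd} \tag{5}
$$
by (2). The restrictions of $Z$ to different cubes of side $2^{-J}$ are also independent.

The statistic $G(Z_0)$ is unbiased for $G(a_0)$, but it ignores all finer details. Balancing that omission against $1/\Omega$ gives the rate $(n\log n)^{-s/(2s+d)}$. The statistic $G(\sum_jZ_j)$ includes the details, but is far too variable. We therefore consider
$$
z\mapsto G\Big(\sum_{j=0}^Rz^jZ_j\Big).
$$
Its variance is moderate when $|z|$ is small. Under Assumption 1, its mean is well behaved on a disc of radius greater than one. This suggests evaluating its Taylor polynomial at $z=1$. Writing $[z^k]$ for the $k$th Taylor coefficient at zero, define
$$
H(w)=\sum_{k=0}^R[z^k]\,G\Big(\sum_{j=0}^Rz^jw_j\Big)=\sum_{m_1+2m_2+\dots+Rm_R\le R}G^{(m_1+\dots+m_R)}(w_0)\prod_{j=1}^R\frac{w_j^{m_j}}{m_j!}. \tag{6}
$$
Our estimator is
$$
\hat N=\Omega^{-1}\max(T,0)^{1/r},\qquad T=\operatorname{Re}\int H\{Z(x)\}\,dx. \tag{7}
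$$

We use the smallest level $J=J^*$ for which $(1+2^s)C_0L\,\Omega_J2^{-Js}\le K$. Then
$$
2^{J^*}\asymp(n/\log n)^{1/(2s+d)},\qquad 1/\Omega_{J^*}\asymp\rho_n. \tag{8}
$$
At this level, (2) shows that every $\tau\in\Sigma(s,L)$ satisfies, at every $x$,
$$
|a_j|\le K2^{-js}\quad(j\ge1),\qquad |a_0-\Omega\tau|\le K,\qquad|\bar a-\Omega\tau|\le K2^{-Rs}. \tag{9}
$$

### 3.3 Constructing a lower confidence bound

Now let $r=1$, $\ell=0$ and $s_0\le1$. Restricting the supremum in (3) to rules that are constant on cubes of side $2^{-j}$ gives
$$
\|\Pi_j\tau\|_1\le\|\tau\|_1\qquad\text{for every }\tau\in L_2. \tag{10}
$$
To exploit this, we subtract an estimable bound on the extrapolation error. Let $k_j$ be the smallest even integer that is at least $R/j$, so that $R\le jk_j\le3R$. Define
$$
D(w)=e^{3K/(b-1)}\sum_{j=1}^R\left(\frac{b^jw_j}{K}\right)^{k_j}.
$$

**Algorithm 1.** Lower confidence bound for $\|\tau\|_1$.

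1. With a further independent white noise $W''$, form $Y^\pm=Y\pm n^{-1/2}W''$. These are independent copies of the experiment with sample size $n/2$. Use $n/2$ in place of $n$ in $\Omega_J$, $Z$ and $J^*$, keeping $K=\kappa\log n$.
2. For each $J$ with $n^{1/(d+3)}\le2^J\le n^{1/d}$, let $S_J$ be the set of $x$ at which $|\Omega_J\Delta_jY^-(x)|\le2t_j$ for all $1\le j\le R$. Here $t_j=3\cdot2^{jd/2}(K\log n)^{1/2}$.
3. Compute $Z$ from $Y^+$, and let $T_J=\operatorname{Re}\int_{S_J}[H\{Z(x)\}-D\{Z(x)\}]\,dx$.
4. Return $\hat B=\max_J\ \Omega_J^{-1}(T_J-E|\xi|-2)$.

## 4. Theoretical details

### 4.1 Bias and variance

The next two lemmas concern a single point $x$. Their constants depend only on $r$, $p$ and $b$.

**Lemma 2.** (Extrapolation error) Let $a\in\mathbb R^{R+1}$.

(i) If $|a_j|\le Kb^{-j}$ for all $j\ge1$, then $|H(a)-G(\bar a)|\le C(1+|a_0|)^{r-1}e^{-K/(\sqrt b-1)}$.

(ii) If $r=1$ and $K$ exceeds a constant, then $|H(a)-G(\bar a)|\le1+D(a)$ for every $a$.

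**Lemma 3.** (Moments of the estimator) We have $E\,H(Z)=H(a)$ and $E\,D(Z)=D(a)$. If $0<\eta\le2^{-d}$ and $\sum_{j\ge1}\eta^j|a_j|\le K$, then
$$
E|H(Z)-G(a_0)|^2\le C(1+|a_0|)^{2r-2}e^{36K}\eta^{-2R}.
$$

Since $R$ is proportional to $\kappa\log n$, the variance at a point is inflated by only a small power of $n$. Averaging over the $2^{Jd}$ independent cubes removes this factor.

### 4.2 The minimax rate

**Theorem 1.** (Upper bound) Let $d\ge1$, $r\ge1$ and $s,L>0$. Take $s_0=s$, $J=J^*$, and $\kappa>0$ sufficiently small in terms of $r,s,d$. Then there is a constant $C$ such that, for all large $n$,
$$
\sup_{\tau\in\Sigma(s,L)}E_\tau\big(\hat N-\|\tau\|_r\big)^2\le C\rho_n^2.
$$

**Theorem 2.** (Lower bound) If in addition $r$ is not an even integer, there is $c>0$ such that
$$
\liminf_{n\to\infty}\ \inf_{\tilde N}\ \sup_{\tau\in\Sigma(s,L)}\Pr\nolimits_\tau\big(|\tilde N-\|\tau\|_r|\ge c\rho_n\big)\ge\frac12,
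$$
where the infimum is over all estimators.

Together these results settle the problem of Lepski et al. (1999), in every dimension. They also show that Hölder balls are strictly easier than the Besov balls of Han et al. (2020). Lemma 2(i) indicates why. It uses uniform control of the fine details, whereas a Besov ball with finite integrability index permits occasional large ones.

### 4.3 Validity and adaptation

**Theorem 3.** (Lower confidence bound without smoothness) Fix $s_0\in(0,1]$, and take $\kappa>0$ sufficiently small in terms of $s_0$ and $d$. For all large $n$,
$$
\sup_{\tau\in L_2}\Pr\nolimits_\tau\big(\hat B>\|\tau\|_1\big)\le n^{-1/10}.
$$
Moreover, for every $s\in[s_0,1]$ and $L>0$ there is a constant $C$ such that, for all large $n$,
$$
\sup_{\tau\in\Sigma(s,L)}\Pr\nolimits_\tau\big(\hat B<\|\tau\|_1-C\rho_n\big)\le n^{-1/10}.
$$

The statistic $\hat B$ uses neither $s$ nor $L$. By Theorem 2, its shortfall could not be of smaller order even if both were known and validity were required only on $\Sigma(s,L)$.

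The statistic $\int dY$ estimates $\int\tau$ with Gaussian error of variance $1/n$, and $n^{-1/2}\log n=o(\rho_n)$. Hence (3) gives the following.

**Corollary 1.** (Value of the optimal rule) The minimax rate for estimating $\theta^+$ on $\Sigma(s,L)$ is $\rho_n$, for every $s>0$. The bound $\frac12(\hat B+\int dY-n^{-1/2}\log n)$ satisfies both conclusions of Theorem 3 for $\theta^+$, with error probability at most $2n^{-1/10}$.

## 5. Implementation

The sum (6) need not be enumerated. It can be computed from $G(w_0),\dots,G^{(R)}(w_0)$ by forming the powers of $\sum_{j\ge1}z^jw_j$ and discarding terms of degree above $R=O(\log n)$. In Algorithm 1 all integrands are piecewise constant, so the integrals are sums of polynomially many terms. The randomization in (7) can be removed by taking the conditional expectation of $\hat N$ given $Y$, which does not increase the mean squared error.

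## 6. Discussion

We have determined the minimax rate for non-even $L_r$ norms, and for the optimal policy value, on Hölder balls. The rate is the sup-norm estimation rate $(\log n/n)^{s/(2s+d)}$ divided by $\log n$.

Our results have limits. Theorem 1 uses knowledge of $s$ and $L$. Theorem 3 removes this requirement only for $r=1$ and $s\le1$, because (10) fails for projections of higher degree. We have not treated unknown covariate distributions or propensity scores. The constant $\kappa$ is small and we have done no numerical study, so we make no claim about gains at practical sample sizes. A similar logarithmic gap arises for the entropy of a Hölder density (Han, Jiao, Weissman and Wu, 2020), and it would be interesting to know whether extrapolation closes it too.

## Appendix A. Proofs of main results

### A.1 Proof of Lemma 1

For $w=x+iy$ we have $|\sin(w)/w|\le e^{|y|}\min(1,1/|x|)$. Therefore
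$$
|\phi(x+iy)|\le Ce^{|y|}(1+|x|)^{-2p}.
$$
Since $2p>r+1$, the integral defining $G$ converges locally uniformly, so $G$ is entire. Also $E|\xi|^r<\infty$.

The identity
$$
G'(w)=r\int\operatorname{sgn}(t)|t|^{r-1}\phi(w-t)\,dt
$$
holds for real $w$, and hence for all $w$ because both sides are entire. It gives $|G'(x+iy)|\le C(1+|x|)^{r-1}e^{|y|}$. Integrating along the segment from $u$ to $u+w$,
$$
|G(u+w)-G(u)|\le C(1+|u|)^{r-1}\,|w|(1+|w|)^{r-1}e^{|w|}\le C'(1+|u|)^{r-1}e^{2|w|}.
$$
The second bound follows from $\big||u+\xi|^r-|u|^r\big|\le r|\xi|(|u|+|\xi|)^{r-1}$. The statements for $r=1$ follow from the triangle inequality and Jensen's inequality, since $E\xi=0$. ∎

### A.2 Proof of Lemma 2

Let $\gamma_k=[z^k]G(\sum_jz^ja_j)$. Then
$$
\gamma_0=G(a_0),\qquad H(a)=\sum_{k\le R}\gamma_k,\qquad G(\bar a)=\sum_{k\ge0}\gamma_k.
$$

(i) On the circle $|z|=\sqrt b$ we have $|\sum_{j\ge1}z^ja_j|\le K/(\sqrt b-1)$. Lemma 1 and Cauchy's estimate, applied after subtracting $G(a_0)$, give
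$$
|\gamma_k|\le C(1+|a_0|)^{r-1}e^{2K/(\sqrt b-1)}b^{-k/2},\qquad k\ge1.
$$
Sum over $k>R$, and note that $b^{-R/2}\le e^{-3K/(\sqrt b-1)}$ by (4).

(ii) Let $\lambda=\max_{j\ge1}(b^j|a_j|/K)^{1/j}$, so that $|a_j|\le K(\lambda/b)^j$. If $\lambda\le1$, the claim follows from (i), since $D(a)\ge0$.

Suppose that $\lambda>1$. On the circle $|z|=1/\lambda$ we have $|\sum_{j\ge1}z^ja_j|\le K/(b-1)$. Hence $|\gamma_k|\le Ce^{2K/(b-1)}\lambda^k$ for $k\ge1$. As $G$ is 1-Lipschitz,
$$
|H(a)-G(\bar a)|\le\sum_{k=1}^R|\gamma_k|+\sum_{j=1}^R|a_j|\le\Big(CRe^{2K/(b-1)}+\frac K{b-1}\Big)\lambda^R\le e^{3K/(b-1)}\lambda^R
$$
for large $K$. Every term in the sum defining $D(a)$ is non-negative. The term whose index $j$ attains $\lambda$ equals $\lambda^{jk_j}\ge\lambda^R$. So the right-hand side is at most $D(a)$. ∎

### A.3 Proof of Lemma 3

Each $\zeta_j$ has a rotation-invariant Gaussian law on $\mathbb C$. By the mean value property, $E\,F(a_j+\zeta_j)=F(a_j)$ for any entire $F$ of at most exponential growth. This applies to monomials and, by Lemma 1 and Cauchy's estimate, to all derivatives of $G$. Both $H$ and $D$ are finite sums of products of such functions of distinct coordinates. The first claim follows by independence.

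For $|z|=\eta$, write $\sum_jz^jZ_j=a_0+U(z)$. The mean of $U(z)$ has modulus at most $K$. Its real and imaginary parts are independent Gaussians, each with variance
$$
\sum_{j\ge0}\eta^{2j}v_j\le K\sum_{j\ge0}2^{-jd}\le2K
$$
by (5). A centred Gaussian $X$ with variance at most $2K$ has $Ee^{4|X|}\le2e^{16K}$. Thus $Ee^{4|U(z)|}\le4e^{36K}$, and Lemma 1 gives
$$
E|G\{a_0+U(z)\}-G(a_0)|^2\le C(1+|a_0|)^{2r-2}e^{36K}.
$$
By Cauchy's formula,
$$
H(Z)-G(a_0)=\frac1{2\pi}\int_0^{2\pi}\big[G\{a_0+U(\eta e^{it})\}-G(a_0)\big]\sum_{k=0}^R\eta^{-k}e^{-ikt}\,dt.
$$
The inner sum has modulus at most $2\eta^{-R}$. Minkowski's inequality completes the proof. ∎

### A.4 Proof of Theorem 1

Let $u(x)=1+\Omega|\tau(x)|$ and $N=\Omega\|\tau\|_r$. Then $\|u\|_r\le1+N$, and $1+|a_0|\le(1+K)u$ by (9).

*Bias.* By (9), Lemma 2(i) applies at every $x$. It gives
$$
|H(a)-G(\bar a)|\le C(1+K)^{r-1}e^{-K/(\sqrt b-1)}u^{r-1}\le Cu^{r-1}.
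$$
Next, $|\bar a-\Omega\tau|\le K2^{-Rs}\le C$. The two bounds of Lemma 1 therefore give $\big|G(\bar a)-|\Omega\tau|^r\big|\le Cu^{r-1}$. By Lemma 3 and Hölder's inequality,
$$
|ET-N^r|\le C\int u^{r-1}\le C(1+N)^{r-1}.
$$

*Variance.* By (9), Lemma 3 applies with $\eta=2^{-d}$. Hence
$$
\operatorname{var}[\operatorname{Re}H\{Z(x)\}]\le Ce^{AK}u(x)^{2r-2},
$$
where $A$ depends only on $s$ and $d$. Let $I$ range over the dyadic cubes of side $2^{-J}$. By independence across cubes, and Minkowski's inequality within each cube,
$$
\operatorname{var}T\le Ce^{AK}\sum_I\Big(\int_Iu^{r-1}\Big)^2\le Ce^{AK}\Big(\max_I\int_Iu^{r-1}\Big)\int u^{r-1}.
$$
Hölder's inequality gives $\int_Iu^{r-1}\le2^{-Jd/r}\|u\|_r^{r-1}$. Therefore
$$
\operatorname{var}T\le Cn^{A\kappa}2^{-Jd/r}(1+N)^{2r-2}.
$$
Choose $\kappa<d/\{Ar(2s+d)\}$. Then $n^{A\kappa}2^{-Jd/r}\to0$ by (8), and so
$$
E(T-N^r)^2\le C(1+N)^{2r-2}.
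$$

*Taking the root.* For $x,y\ge0$ we have both $|x^r-y^r|\ge y^{r-1}|x-y|$ and $|x^r-y^r|\ge|x-y|^r$. If $N\ge1$, the first inequality gives $|\Omega\hat N-N|\le|T-N^r|/N^{r-1}$. If $N<1$, the second gives $|\Omega\hat N-N|\le1+|T-N^r|$. In both cases $E(\Omega\hat N-N)^2\le C$. The result follows from (8). ∎

### A.5 Proof of Theorem 2

*Step 1: two laws with matching moments.* Let $m=\lceil\log n\rceil$ and $q=2pm$. On $[-\pi,\pi]$, consider the probability density
$$
\omega(t)=c_m\left\{\frac{\sin(mt/2)}{\sin(t/2)}\right\}^{2p}=\sum_{|k|<pm}\omega_ke^{ikt}.
$$
It is a multiple of a power of the Fejér kernel, so $\omega_k=\omega_{-k}\ge0$. The ratio in braces has modulus at most $\min(m,\pi/|t|)$, and is at least $2m/\pi$ when $|t|\le\pi/m$. Hence $c_m\asymp m^{1-2p}$ and, since $2p>r+1$,
$$
\sum_k\omega_k=\omega(0)\asymp m,\qquad\int|t|^r\omega(t)\,dt\le Cm^{-r}. \tag{11}
$$

Let $\nu_\pm$ be the law of $\sin(t/2)$ when $t$ has density $(1\pm\cos qt)\,\omega(t)$. These are probability laws because $\omega$ has degree less than $q$. Both are symmetric, so their odd moments vanish. For $l\le pm$, the function $\sin^{2l}(t/2)\,\omega(t)$ is a trigonometric polynomial of degree less than $q$, and so is orthogonal to $\cos qt$. Thus $\nu_+$ and $\nu_-$ have the same moments up to order $q$.

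Let $\mu_\pm=\int|v|^r\,d\nu_\pm(v)$. By (11), $\mu_\pm\le Cm^{-r}$. Also,
$$
\mu_+-\mu_-=2\sum_k\omega_k\beta_{q+k},\qquad\beta_l:=\int_{-\pi}^\pi|\sin(t/2)|^r\cos(lt)\,dt.
$$
A classical integral (Gradshteyn and Ryzhik, 2007, §3.631), combined with the reflection formula, gives
$$
\beta_l=-2^{1-r}\Gamma(r+1)\sin(\pi r/2)\,\frac{\Gamma(l-r/2)}{\Gamma(l+r/2+1)},\qquad l>r/2.
$$
Since $r$ is not an even integer, the $\beta_l$ with $pm\le l\le3pm$ have a common sign and are of exact order $m^{-r-1}$. So $|\mu_+-\mu_-|\ge cm^{-r}$ by (11). Together with $\mu_\pm\le Cm^{-r}$, this yields
$$
|\mu_+^{1/r}-\mu_-^{1/r}|\ge c'/m. \tag{12}
$$

*Step 2: priors on signals.* Fix a non-zero smooth $\psi$ supported in the open unit cube. For $1/h$ an integer, divide $[0,1]^d$ into cubes $I$ of side $h$ with lower corners $x_I$. Put
$$
\tau_v(x)=c_0Lh^s\sum_Iv_I\,\psi\{(x-x_I)/h\},\qquad|v_I|\le1.
$$
For a small constant $c_0=c_0(\psi,s,d)$, all these signals lie in $\Sigma(s,L)$.

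A sufficient statistic consists of independent $N(\lambda v_I,1)$ variables, where $\lambda^2=nc_0^2L^2h^{2s+d}\|\psi\|_2^2$. Take the largest $h$ for which $\lambda^2\le q/e^2$. Then $h\asymp(\log n/n)^{1/(2s+d)}$ and $h^s/m\asymp\rho_n$. Draw the $v_I$ independently, either all from $\nu_+$ or all from $\nu_-$.

*Step 3: the mixtures are indistinguishable.* Relative to $N(0,1)$, the law of one coordinate has density $\sum_l\lambda^lE(v^l)\mathrm{He}_l/l!$. Here the Hermite polynomials $\mathrm{He}_l$ are orthogonal, with squared norms $l!$. By the Cauchy–Schwarz inequality and $l!\ge(l/e)^l$, the total variation distance for one coordinate is at most
$$
\Big(\sum_{l>q}\frac{\lambda^{2l}}{l!}\Big)^{1/2}\le\Big(\sum_{l>q}e^{-l}\Big)^{1/2}\le e^{-q/2}\le n^{-2}.
$$
For large $n$ there are $h^{-d}\le n$ coordinates. So the two mixtures are within $1/n$ in total variation.

*Step 4: the norms are separated.* We have
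$$
\|\tau_v\|_r=c_0Lh^s\|\psi\|_r\Big(h^d\sum_I|v_I|^r\Big)^{1/r}.
$$
The average in parentheses has mean $\mu_\pm$ and standard deviation at most $h^{d/2}=o(m^{-r})$. Its $r$th root is therefore $\mu_\pm^{1/r}+o_P(1/m)$.

By (12), there are $c>0$ and numbers $N_\pm$ with $|N_+-N_-|\ge5c\rho_n$ such that, under the respective priors, $|\|\tau_v\|_r-N_\pm|\le c\rho_n$ with probability tending to one. Given an estimator $\tilde N$, decide for whichever of $N_\pm$ is closer to it. By Step 3, this test errs with probability at least $1/2-o(1)$ under one of the priors. Outside an event of probability $o(1)$, an error implies $|\tilde N-\|\tau_v\|_r|\ge c\rho_n$. ∎

### A.6 Proof of Theorem 3

Take $\kappa\le1/2$. In Steps 1 and 2, constants depend only on $p$, $d$ and $s_0$, and $\tau\in L_2$ is arbitrary.

*Step 1: screening.* Write $\Omega_J\Delta_jY^-=a_j+\varepsilon_j$. Each $\varepsilon_j(x)$ is centred Gaussian with variance at most $K2^{jd}$, so
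$$
\Pr\{|\varepsilon_j(x)|>t_j\}\le2n^{-9/2}.
$$
For small $\kappa$ and large $n$, there are at most $n^3$ distinct such variables as $J$, $j$ and $x$ vary. Hence the event $\mathcal E$ that $|\varepsilon_j(x)|\le t_j$ for all of them has probability at least $1-2n^{-3/2}$. On $\mathcal E$,
$$
|a_j(x)|\le3t_j=9\kappa^{-1/2}K2^{jd/2}\qquad(x\in S_J,\ j\ge1). \tag{13}
$$

*Step 2: concentration.* Condition on a value of $Y^-$ in $\mathcal E$, and fix $x\in S_J$. By (13), Lemma 3 applies with $\eta=\kappa^{1/2}2^{-d}/18$. Thus, for large $n$,
$$
E|H(Z)-G(a_0)|^2\le Ce^{36K}\eta^{-2R}\le n^{C\kappa\log(1/\kappa)}.
$$

For the penalty, note that $E|\zeta_j|^{2k}=(2v_j)^kk!\le(2v_jk)^k$ and that $k_j\le3R\le CK$. With (5) and (13), this gives
$$
(E|Z_j|^{2k_j})^{1/(2k_j)}\le C\kappa^{-1/2}K2^{jd/2}.
$$
Since $jk_j\le3R$, it follows that
$$
\{E|D(Z)|^2\}^{1/2}\le e^{3K/(b-1)}R\,(C\kappa^{-1/2})^{3R}\le n^{C\kappa\log(1/\kappa)}.
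$$

By independence across cubes, the conditional variance of $T_J$ is at most $2^{-Jd}n^{C\kappa\log(1/\kappa)}$. We have $2^{Jd}\ge n^{1/4}$, so this is at most $n^{-1/8}$ once $\kappa$ is small. There are $O(\log n)$ levels $J$. By Lemma 3 and Chebyshev's inequality, with probability at least $1-n^{-1/10}$ the event $\mathcal E$ holds and
$$
\Big|T_J-\int_{S_J}\{H(a)-D(a)\}\Big|\le1\qquad\text{for all }J. \tag{14}
$$
We work on this event from now on.

*Step 3: validity.* Lemmas 1 and 2(ii) give $H(a)-D(a)\le|\bar a|+E|\xi|+1$ at every $x$. By (10),
$$
\int_{S_J}|\bar a|\le\Omega_J\|\Pi_{J+R}\tau\|_1\le\Omega_J\|\tau\|_1.
$$
With (14), we obtain $T_J\le\Omega_J\|\tau\|_1+E|\xi|+2$ for every $J$. Hence $\hat B\le\|\tau\|_1$.

*Step 4: accuracy.* Let $\tau\in\Sigma(s,L)$ with $s\in[s_0,1]$. By (8), the level $J=J^*$ is among those used in Algorithm 1 when $n$ is large. At this level, (9) gives $|a_j|\le Kb^{-2j}\le t_j$ for $j\ge1$. So $S_J=[0,1]^d$ on $\mathcal E$.

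For large $n$ we also have
$$
D(a)\le e^{3K/(b-1)}Rb^{-R}\le Re^{-3K/(b-1)}\le1.
$$
Lemma 2(i) gives $|H(a)-G(\bar a)|\le1$, and (9) gives $|\bar a-\Omega_J\tau|\le1$. Since $G(\bar a)\ge|\bar a|$, it follows that $H(a)-D(a)\ge\Omega_J|\tau|-3$ at every $x$. By (14),
$$
\hat B\ge\|\tau\|_1-\frac{6+E|\xi|}{\Omega_{J^*}}.
$$
The result follows from (8). ∎
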